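\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{On the irreducibility of Weyl and Weyl--Kac characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible character of a complex simple Lie algebra of rank at least two, once its factors of Weyl denominator type are removed, is a monomial or an absolutely irreducible Laurent polynomial. This settles the cases of $G_2$ and $F_4$ left open in C.~S.~Rajan's irreducibility theorem, and proves in every type the stronger statement that he suggested. For primitive weights of symmetrizable Kac--Moody algebras, we also describe all divisors of the character in the Grothendieck ring.
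\end{abstract}
\maketitle

\section{Introduction}

Rajan proved in \cite{R04} that a tensor product of non-trivial finite dimensional irreducible modules of a complex simple Lie algebra $\lie g$ determines its factors. In \cite{R14} he proposed a stronger reason for this: in rank at least two, the characters should themselves be irreducible, apart from some obvious factors. To describe these, let $P$ be the weight lattice and $W$ the Weyl group. For a dominant weight $\lambda$ and a root $\al$ with coroot $h_\al$, put
\begin{equation}\label{defU}
U_\lambda=\sum_{w\in W}(-1)^{\ell(w)}e^{w(\lambda+\rho)-(\lambda+\rho)},\qquad
d_\al=\gcd\{(w(\lambda+\rho))(h_\al):w\in W\}.
\end{equation}
Then
\begin{equation}\label{defC}
C_\lambda=U_\lambda\Big/\prod_{\al>0}(1-e^{-d_\al\al})
\end{equation}
belongs to $\bz[P]$. We call $\lambda$ \emph{primitive} if all $d_\al$ equal $1$. In that case $e^\lambda C_\lambda$ is the character of the irreducible module $L(\lambda)$.

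The main theorem of \cite{R14} says that if $C_\lambda\ne1$, then its $W$--invariant translate is irreducible in $\bc[P]^W$. Two problems are left open in \cite[Section 2]{R14}. First, the proof has a gap for an infinite family of weights in each of the types $G_2$ and $F_4$. For these the theorem is conditional on a hypothesis called Assumption NMFG. Second, Rajan suggests that $C_\lambda$ should stay irreducible in the larger ring $\bc[P]$. This is known in type $A$, by work of Dvornicich and Zannier \cite{DZ} and of Rajan \cite{R14}. Irreducibility in $\bc[P]^W$ shows that $W$ permutes the components of the hypersurface $C_\lambda=0$ transitively, whereas irreducibility in $\bc[P]$ shows that there is only one component. We are not aware of later progress on either problem. Our first result solves both. Write $P_\bq=P\otimes\bq$.

\begin{thm}\label{mainthm}
Let $\lie g$ be a finite dimensional complex simple Lie algebra of rank at least two and let $\lambda$ be a dominant integral weight. Then either $C_\lambda=1$, or $C_\lambda$ is irreducible in $\bc[P_\bq]$, and hence in $\bc[P]$.
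\end{thm}

Unique factorization of tensor products was extended to Kac--Moody algebras by Venkatesh and Viswanath \cite{VV}, and its analogue for Borcherds--Kac--Moody algebras was worked out by Reif and Venkatesh \cite{RV}. Those papers compare products of characters, and do not ask whether a single character factors. It turns out that a new kind of factor appears in infinite type, coming from free product decompositions in the Weyl group. Let $\mathcal K$ be the Grothendieck ring of the integrable modules in category $\mathcal O$. Primitive weights are defined as above, using real roots. We put $\Pi(\lambda)=\{i:\lambda(h_i)>0\}$, where the $h_i$ are the simple coroots.

\begin{thm}\label{introKM}
Let $\lie g$ be an indecomposable symmetrizable Kac--Moody algebra of rank at least two and let $\lambda$ be primitive, with $\Pi(\lambda)\neq\emptyset$. Then $\ch L(\lambda)$ is a product of irreducible elements of $\mathcal K$, uniquely up to order and units.
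\begin{enumerate}
\item[(i)] If all off-diagonal entries of the Cartan matrix are $0$ or $-1$, then $\ch L(\lambda)$ is irreducible.
\item[(ii)] Suppose that $(\lambda+\rho)(h_i)$ does not divide $\al_j(h_i)(\lambda+\rho)(h_j)$ whenever $i\in\Pi(\lambda)$ and $j$ is adjacent to $i$. Join two elements $i,j$ of $\Pi(\lambda)$ if $s_is_j$ has finite order. Then the irreducible factors are in bijection with the connected components of this graph.
\end{enumerate}
\end{thm}
\noindent
We deduce this from Theorem \ref{KMthm}, which describes the divisors of $\ch L(\lambda)$ for every primitive $\lambda$.

\vskip 2mm
Our proofs rest on the idea of \cite{VV,RV}: take logarithms, and look at the first monomials of $\log U_\lambda$ supported on a connected set of simple roots. We apply it to a factorization
\[
e^{-\lambda}\ch L(\lambda)=FG
\]
whose factors are unknown. An arithmetic argument shows that, for primitive $\lambda$ and each simple root $\al_i$, one of $F$ and $G$ contains no non-trivial power of $e^{-\al_i}$. If the factors are $W$--invariant up to monomials, the logarithm of that factor is fixed by $s_i$. So the logarithm of the character splits into two parts, and each simple reflection fixes one of them. This imposes linear relations on the coefficients of $\log U_\lambda$, and we find monomials at which they fail. To pass from $\bc[P]^W$ to $\bc[P]$, we study the stabilizers of the irreducible factors. Rajan's proof also combines an arithmetic step in rank one with induction on the rank, and we owe that outline to him. The proofs of our theorems do not use his results.

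Section \ref{prelim} fixes the notation and reduces Theorem \ref{mainthm} to primitive weights. Section \ref{logs} contains the arithmetic step and the computations with logarithms. The theorems are proved in Section \ref{irred}, which ends with examples.

\section{Preliminaries}\label{prelim}

\subsection{Kac--Moody algebra}
Our reference is \cite{K}. Let $\lie g$ be an indecomposable symmetrizable Kac--Moody algebra over $\bc$, with simple roots $\al_i$ and simple coroots $h_i$ indexed by $I=\{1,\dots,n\}$, $n\ge2$. We write $Q$, $Q_+$, $P$ and $P_+$ for the root lattice, its positive part, the integral weights and the dominant integral weights. For $i\ne j$ set $m_{ij}=-\al_j(h_i)$, so that $s_i\al_j=\al_j+m_{ij}\al_i$. Vertices $i,j\in I$ are \emph{adjacent} if $m_{ij}\ne0$. A \emph{path} always means an induced path in this graph. For $J\subseteq I$, let $W_J$ be generated by the $s_i$ with $i\in J$. The group $W_{ij}=W_{\{i,j\}}$ is finite exactly when $m_{ij}m_{ji}\le3$.

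\subsection{Characters}
Fix $\lambda\in P_+$ and put
\[
v=\lambda+\rho,\qquad a_i=v(h_i),\qquad X^\beta=e^{-\beta},\qquad X_i=X^{\al_i}.
\]
With $U_\lambda$ as in \eqref{defU}, the Weyl--Kac formula and the denominator identity read
\begin{equation}\label{WK}
\chi:=e^{-\lambda}\ch L(\lambda)=U_\lambda/U_0,\qquad U_0=\prod_{\al>0}(1-X^\al)^{\mult\al}.
\end{equation}
For a power series $f$, let $f|_J$ be the result of setting $X_k=0$ for all $k\notin J$. We abbreviate $f|_{\{i\}}$ and $f|_{\{i,j\}}$ to $f|_i$ and $f|_{ij}$. The series $U_\lambda|_J$ is the numerator attached to the subdiagram $J$ and the numbers $(a_i)_{i\in J}$. In particular
\[
\chi|_i=[a_i](X_i),\qquad\text{where }[a](x)=1+x+\dots+x^{a-1}.
\]

\subsection{Primitive dominant weights}
Define $d_\al$ by \eqref{defU} for every real root $\al$, and set $d_i=d_{\al_i}$. Note that $d_{w\al}=d_\al$ for $w\in W$.

\begin{lem}\label{gcd}
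The integer $d_i$ is the greatest common divisor of $a_i$ and the numbers
\[
m_{ii_1}m_{i_1i_2}\cdots m_{i_{r-1}i_r}a_{i_r},
\]
where $i,i_1,\dots,i_r$ runs over all walks starting at $i$.
\end{lem}
\begin{proof}
Since $s_jh_k=h_k+m_{kj}h_j$ for $j\neq k$, the smallest $W$--stable lattice containing $h_i$ is spanned by $h_i$ and the elements $m_{ii_1}\cdots m_{i_{r-1}i_r}h_{i_r}$. Now apply $v$.
\end{proof}

Suppose that $\lie g$ is finite dimensional. By the lemma, $d_i$ divides $m_{ij}d_j$. So the vectors $d_\al\al$ form an irreducible root system with Weyl group $W$, simple roots $d_i\al_i$ and simple coroots $h_i/d_i$. For this system $v$ is integral, regular and dominant, the corresponding highest weight is primitive, and its normalized character is $C_\lambda$. Thus \emph{it suffices to prove Theorem \ref{mainthm} for primitive $\lambda$.}

The lemma also shows that $d_\al=d:=\gcd(a_1,\dots,a_n)$ for long roots, and that $d_\al\in\{d,rd\}$ for short roots, where $r$ is the ratio of squared root lengths. So, when $C_\lambda\neq1$, the denominator in \eqref{defC} agrees up to a monomial with the one used in \cite{R14}.

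\begin{defn}
A vertex $i$ is \emph{active} if $a_i>d_i$. For a connected set $J\ni i$, it is \emph{$J$--active} if it is active for the subdiagram $J$ and the numbers $(a_k)_{k\in J}$. A neighbour $j$ of $i$ \emph{moves} $i$ if $a_i\nmid m_{ij}a_j$, that is, if $i$ is $\{i,j\}$--active.
\end{defn}

By Lemma \ref{gcd}, a $J$--active vertex remains so when $J$ is enlarged. Also, if there is an active vertex, then some vertex is moved by a neighbour. For primitive $\lambda$, the set of active vertices is $\Pi(\lambda)$.

\subsection{Admissible series}
We identify $\mathcal K$, by taking characters, with the ring of $W$--invariant sums $\sum_{\mu\in P}n_\mu e^\mu$, $n_\mu\in\bz$, whose support lies in finitely many sets of the form $\mu-Q_+$.

\begin{defn}
A series $F\in\bc[[X_1^{1/M},\dots,X_n^{1/M}]]$, $M\ge1$, is \emph{admissible} if
\begin{enumerate}
\item its constant term is $1$ and its coefficients are algebraic integers;
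\item for each $i$, the coefficient of every monomial in the other variables is a polynomial in $X_i^{1/M}$.
\end{enumerate}
We set $\Pi(F)=\{i:F|_i\ne1\}$. We say that $F$ is \emph{stable under $s_i$} if $s_iF$ is a monomial times $F$, and \emph{stable} if this holds for all $i$. Monomials may have any non-zero coefficient and any rational exponents.
\end{defn}

\begin{lem}\label{normal}
After multiplying the factors by scalars and exponentials,
\begin{enumerate}
\item[(i)] a factorization of $\ch L(\lambda)$ in $\mathcal K$ becomes a factorization of $\chi$ into stable admissible series;
\item[(ii)] for finite dimensional $\lie g$, a factorization of $\chi$ in $\bc[P_\bq]$ becomes a factorization into admissible polynomials.
\end{enumerate}
\end{lem}
\begin{proof}
For some $M$, the factors lie in a Laurent polynomial ring over $R[X_1^{-1},\dots,X_n^{-1}]$, where $R=\bc[[X_1^{1/M},\dots,X_n^{1/M}]]$. The $X_i^{1/M}$ are prime in $R$ and $\chi$ has constant term $1$. So the factors can be normalized to elements of $R$ with constant term $1$.

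In (i) the scalars needed are $\pm1$. Moreover, an $\al_i$--string in the support of an element of $\mathcal K$ is symmetric and bounded on one side, hence finite.

In (ii), substitute $X_i^{1/M}=t^{N^i}$ with $N$ so large that the monomials of a given factor $F$ stay distinct. Then $F$ divides a polynomial in $1+t\bz[t]$. Its reciprocal roots, and therefore its coefficients, are algebraic integers.
\end{proof}

\section{Logarithm expansion of the factors}\label{logs}

\subsection{The Weyl group action}
We need the following form of \cite[Lemma 2]{VV}; see also \cite[Section 3.1]{RV}.

\begin{lem}\label{weyl}
Fix a reduced word for $w\in W$. The coefficient of $\al_k$ in $v-wv$ is zero if $s_k$ does not occur in the word, and is at least $a_k$ otherwise. It equals $a_k$ if and only if $s_k$ occurs once and commutes with every letter to its right.
\end{lem}
\begin{proof}
Let the word be $s_{i_l}\cdots s_{i_1}$ and put $w_t=s_{i_t}\cdots s_{i_1}$. Then $v-wv=\sum_t v(w_{t-1}^{-1}h_{i_t})\al_{i_t}$, and each $w_{t-1}^{-1}h_{i_t}$ is a positive coroot. If $t$ is least with $i_t=k$, this coroot is $h_k$ plus a non-negative combination of the other simple coroots. Since $h_k$ is antidominant for $W_{I\setminus\{k\}}$, its stabilizer in that group is generated by the $s_j$ with $m_{kj}=0$. This gives the case of equality.
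\end{proof}

\subsection{Logarithm of $U_\lambda$}
For a series $F$ with constant term $1$, write $\log F=\sum_\beta c_F(\beta)X^\beta$. We regard $c_F$ as a function on $Q\otimes\bq$ which vanishes outside the positive cone. Put $c=c_\chi$ and $u=c_{U_\lambda}$. By \eqref{WK},
\begin{equation}\label{cup}
c=u+p,\qquad p(\beta)=\sum_{k\ge1,\ \beta/k\text{ a positive root}}\frac{\mult(\beta/k)}{k}.
\end{equation}
We have $p(\gamma)=1$ for a positive real root $\gamma$, and $p(s_i\beta)=p(\beta)$ for $\beta\notin\bq\al_i$.

For $K\subseteq I$ and for adjacent vertices $i,k$, set
\[
\beta_K=\sum_{k\in K}a_k\al_k,\qquad \varphi_{ik}=\frac{1-X_i^{a_i+m_{ik}a_k}}{1-X_i^{a_i}}.
\]
The monomials $X^{\beta_K}$ are the ones used in \cite{VV,RV}, and parts (i) and (ii) below come from there.

\begin{prop}\label{values}
\begin{enumerate}
\item[(i)] If the coefficient of some $\al_k$ in $\beta$ is non-zero and less than $a_k$, then $u(\beta)=0$.
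\item[(ii)] If $K$ is a path, then $u(\beta_K)=-1$.
\item[(iii)] Let $i,j$ be adjacent and let $0\le t\le m_{ij}a_j$. Then $u(t\al_i+a_j\al_j)$ is $-1$ if $t\in a_i\bz$, and is $0$ otherwise.
\item[(iv)] Let $i,k_1,\dots,k_r,j$ be a path with $r\ge1$, and let $K=\{k_1,\dots,k_r\}$. Then
\[
\sum_{t,t'}u(\beta_K+t\al_i+t'\al_j)X_i^tX_j^{t'}=-\varphi_{ik_1}\varphi_{jk_r}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is immediate from Lemma \ref{weyl}. For a path $K$, let $Z_K=\sum_{K'}\prod_{k\in K'}(-Y_k)$, where $K'$ runs over the subsets of $K$ with no two adjacent vertices. Discard all monomials in which some $X_k$, $k\in K$, has exponent greater than $a_k$. By Lemma \ref{weyl}, this turns $U_\lambda|_K$ into $Z_K$ with $Y_k=X_k^{a_k}$. Hence $u(\beta_K)$ is the coefficient of $\prod_{k\in K}Y_k$ in $\log Z_K$, which depends only on $|K|$. Taking $\lambda=0$ in type $A$, we see from \eqref{WK} that it is $-1$. This proves (ii).

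In (iv), the elements of $W_{K\cup\{i,j\}}$ that survive are the $w\prod_{k\in K'}s_k$ with $w\in W_{ij}$. Their terms add up to $(1-X_i^{a_i})(1-X_j^{a_j})Z_K$, where now $Y_{k_1}$ is multiplied by $\varphi_{ik_1}$ and $Y_{k_r}$ by $\varphi_{jk_r}$. This gives (iv). Similarly, with $K=\{j\}$, the series $U_\lambda|_{ij}$ becomes $(1-X_i^{a_i})(1-\varphi_{ij}X_j^{a_j})$, which gives (iii).
\end{proof}

\subsection{Projection of a factor to a vertex}
From now until the examples, \emph{$\lambda$ is primitive}. The polynomial $\chi|_i$ splits completely over $\bc$. We show that no proper splitting of it extends to $\chi$.

\begin{prop}\label{edge}
Let $\chi=FG$ with $F,G$ admissible. Then for every $i$, one of $F|_i$ and $G|_i$ is $1$. In other words, $\Pi(\lambda)=\Pi(F)\sqcup\Pi(G)$.
\end{prop}
\begin{proof}
Choose a common $M$ for $F$ and $G$. Put $x=X_i^{1/M}$ and $a=Ma_i$, let $y$ denote the remaining variables, and write $U_\lambda=\sum_\gamma n_\gamma(x)y^\gamma$. Then $n_0=1-x^a$. The invariant quadratic form is constant on $Wv$ and is non-zero on $\al_i$. So a line parallel to $\al_i$ which meets $Wv$ meets it in exactly two points, $wv$ and $s_iwv$. Each non-zero $n_\gamma$ therefore has the form
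\begin{equation}\label{binomial}
n_\gamma=\pm x^t(1-x^b),\qquad b=M\,|(wv)(h_i)|.
\end{equation}
By primitivity, the exponents $b$ have greatest common divisor $M$.

Suppose that $F|_i\ne1$ and let $S$ be its set of roots. These are simple roots of $(1-x^a)/(1-x^M)$. We shall prove that $\exp(2\pi\sqrt{-1}/a)\in S$. The same argument applies to $G$, so this is enough.

Not all $n_\gamma$ vanish identically on $S$. Among those which do not, choose one with $\gamma$ of least total degree, and write it as in \eqref{binomial}. Then $\gamma\neq0$ and $a\nmid b$. For $\zeta\in S$, Hensel's lemma gives a root $\xi_\zeta\in\bc[[y]]$ of $F$ with constant term $\zeta$. It is also a root of $U_\lambda=FGU_0$. Hence $\xi_\zeta-\zeta$ has no terms of degree less than $\deg y^\gamma$, and its coefficient of $y^\gamma$ is
\[
\delta_\zeta=-n_\gamma(\zeta)/n_0'(\zeta)=\zeta\, n_\gamma(\zeta)/a.
\]

The leading coefficient of $F|_i$ is a root of unity. Dividing by $F$ one $y$--degree at a time, we get $x^{|S|}=AF+B$, where $A$ and $B$ are power series in $y$ with coefficients polynomial in $x$, all numerical coefficients are algebraic integers, and $\deg_xB<|S|$. The monic polynomial $H=x^{|S|}-B$ vanishes at every $\xi_\zeta$, so $H=\prod_{\zeta\in S}(x-\xi_\zeta)$. Let $H_0(x)$ and $H_\gamma(x)$ be its coefficients of $y^0$ and $y^\gamma$. Then
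\[
-\frac{H_\gamma}{H_0}=\sum_{\zeta\in S}\frac{\delta_\zeta}{x-\zeta}
=\sum_{k\ge0}x^{-k-1}\sum_{\zeta\in S}\zeta^k\delta_\zeta .
\]
As $H_0$ is monic, the inner sums are algebraic integers. Taking $k\equiv-t-1\pmod a$, we find that
\[
z=\frac1a\sum_{\zeta\in S}(1-\zeta^b)
\]
is an algebraic integer.

Since $a\nmid b$, the same sum over the $a$-th roots of unity outside $S$ equals $1-z$. By the Cauchy--Schwarz inequality,
\[
|2z-1|\le\frac1a\sum_{\zeta^a=1}|1-\zeta^b|\le\sqrt2,
\qquad\text{so}\qquad
|z(1-z)|=\tfrac14\,|1-(2z-1)^2|\le\tfrac34 .
\]
The Galois conjugates of $z$ are sums of the same shape and obey the same bound. The norm of the algebraic integer $z(1-z)$ is thus zero. Since $\operatorname{Re}z>0$, we get $z=1$. Now $\operatorname{Re}(1-z)=0$ shows that $\zeta^b=1$ for every $a$-th root of unity $\zeta\notin S$. Hence $S$ contains all primitive $a$-th roots of unity.
\end{proof}

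\subsection{Linked vertices}

\begin{lem}\label{inv}
If $F$ is admissible and stable under $s_i$, and $F|_i=1$, then $c_F\circ s_i=c_F$.
\end{lem}
\begin{proof}
The reflection $s_i$ acts continuously on $\bc[X_i^{\pm1/M}][[X_k^{1/M}:k\ne i]]$ and preserves the degree in each $X_k$, $k\neq i$. Both $F$ and $s_iF$ equal $1$ in degree zero, so $s_iF=F$. Now take logarithms in this ring.
\end{proof}

In particular, suppose that $\chi=FG$ with $F,G$ admissible, $G$ stable under $s_i$ and $G|_i=1$. Then \eqref{cup} gives
\begin{equation}\label{jump}
c_F(\beta)-c_F(s_i\beta)=u(\beta)-u(s_i\beta)\qquad(\beta\notin\bq\al_i).
\end{equation}

\begin{defn}
Distinct vertices $i,j\in\Pi(\lambda)$ are \emph{linked} if $W_{ij}$ is finite and
\begin{equation}\label{alt}
\sum_{w\in W_{ij}}(-1)^{\ell(w)}c(w\beta)\ne0\quad\text{for some }\beta\in Q.
\end{equation}
Let $\Gamma(\lambda)$ be the graph on $\Pi(\lambda)$ whose edges are the linked pairs.
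\end{defn}

\begin{lem}\label{components}
If $\chi=FG$ with $F,G$ stable and admissible, then $\Pi(F)$ is a union of connected components of $\Gamma(\lambda)$.
\end{lem}
\begin{proof}
Let $i\in\Pi(F)$ and $j\in\Pi(G)$, with $W_{ij}$ finite. By Proposition \ref{edge} and Lemma \ref{inv}, $c_F$ is $s_j$--invariant and $c_G$ is $s_i$--invariant. The alternating sum in \eqref{alt} kills both of them, hence also $c=c_F+c_G$.
\end{proof}

\begin{prop}\label{link}
Distinct vertices $i,j\in\Pi(\lambda)$ are linked in each of the following cases:
\begin{enumerate}
\item[(i)] $m_{ij}m_{ji}=1$;
\item[(ii)] $m_{ij}m_{ji}\in\{2,3\}$, and $i$ and $j$ move each other;
\item[(iii)] there is a path $i,k_1,\dots,k_r,j$ with $r\ge1$ such that $k_1$ moves $i$ and $k_r$ moves $j$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) By Proposition \ref{values}(i), $c$ takes the value $1$ at $\al_i$, $\al_j$ and $\al_i+\al_j$. For $\beta=\al_i$ the sum in \eqref{alt} is $c(\al_i)-c(\al_i+\al_j)+c(\al_j)=1$.

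(ii) Write $a=a_i$, $b=a_j$, $m=m_{ij}$ and $m'=m_{ji}$. Thus $a\nmid mb$ and $b\nmid m'a$. Since $mm'<4$, we may assume that $m'a<2b$, after exchanging $i$ and $j$ if necessary. If $mm'=2$, put $t=a$. If $mm'=3$, choose a multiple $t$ of $a$ with $b<m't<2b$; this is possible because $m'a<2b$ and $m'a\ne b$. In both cases $0<t<mb$.

Let $\beta=t\al_i+b\al_j$. As $w$ runs through $W_{ij}$, the coefficient of $\al_j$ in $w\beta$ runs twice through the list
\[
\pm b,\quad\pm(m't-b),\quad\text{and, if $mm'=3$,}\quad\pm(2b-m't).
\]
Apart from $b$, which occurs for $w=1$ and $w=s_i$, these numbers are non-zero and less than $b$. By Proposition \ref{values}(i) and (iii), the alternating sum of $u$ is
\[
u(t\al_i+b\al_j)-u((mb-t)\al_i+b\al_j)=-1.
\]
The alternating sum of $p$ is zero. Indeed, in the plane of $\al_i$ and $\al_j$ the function $p$ is supported on multiples of roots, and in types $B_2$ and $G_2$ each root is fixed by a reflection.

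(iii) Take $\beta=\beta_K$ with $K=\{k_1,\dots,k_r\}$. The alternating sum of $p$ vanishes, since the orbit of $\beta$ avoids $\bq\al_i$. We have $s_i\beta=\beta+T\al_i$ with $T=m_{ik_1}a_{k_1}$. As $a_i\nmid T$, the coefficients of $X_i^0$ and $X_i^T$ in $\varphi_{ik_1}$ are $1$ and $0$. The same holds at $j$. By Proposition \ref{values}(iv), the alternating sum of $u$ is $-1$.
\end{proof}

\begin{cor}\label{simplylaced}
Let $J\subseteq I$ be connected, with $m_{ij}\le1$ for all distinct $i,j\in J$. Then $J\cap\Pi(\lambda)$ lies in one connected component of $\Gamma(\lambda)$.
\end{cor}
\begin{proof}
Join two active vertices by a shortest path in $J$. An inactive vertex $k$ has $a_k=1$, so it moves each of its active neighbours in $J$. Successive active vertices on the path are therefore linked, by Proposition \ref{link}(i) or (iii).
\end{proof}

\section{Irreducibility properties}\label{irred}

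\subsection{Stable factors}\label{stablesec}
In this subsection and the next, $\lie g$ is finite dimensional and $\lambda\ne0$ is primitive. We prove Theorem \ref{mainthm} by induction on $n$, so we assume it in the ranks $2,\dots,n-1$.

The hypothesis is used as follows. Let $J\subsetneq I$ be connected and contain a $J$--active vertex. Let $C^J$ be the polynomial \eqref{defC} for the subdiagram $J$. It divides $\chi|_J$, it is fixed by $W_J$ up to monomials, and $C^J|_i\ne1$ for each $J$--active $i$. It is irreducible, hence prime, in every ring $\bc[X_k^{1/M}:k\in J]$. Consequently:
\begin{equation}\label{IH}
\parbox{0.85\textwidth}{\emph{In a factorization of $\chi$ into admissible polynomials, some factor $F$ has $F|_J$ divisible by $C^J$. For any such $F$, the set $\Pi(F)$ contains all $J$--active vertices.}}
\end{equation}

\begin{prop}\label{stable}
If $\chi=FG$ with $F,G$ stable admissible polynomials, then $F=1$ or $G=1$.
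\end{prop}
\begin{proof}
If $\Pi(F)=\emptyset$, then $c_F$ is $W$--invariant and supported in the positive cone, so $F=1$. Suppose, then, that $\Pi(F)$ and $\Pi(G)$ are both non-empty. By Lemma \ref{components} and Corollary \ref{simplylaced}, there are two root lengths. One of the two sets consists of the long active vertices and the other of the short ones. For $n=2$ this contradicts Proposition \ref{link}(ii). Two cases remain.

\vskip 1.5mm\noindent
\emph{Case 1: type $B_n$ or $C_n$, $n\ge3$.} Write $\al_r=\varepsilon_r-\varepsilon_{r+1}$ for $r<n$ and $\al_n=m\varepsilon_n$, with $m\in\{1,2\}$. Let $v=(l_1,\dots,l_n)$ in these coordinates, so that $a_r=l_r-l_{r+1}$ and $a_n=2l_n/m$. We may assume that $\Pi(F)=\{n\}$. By Lemma \ref{inv}, $c_F$ is symmetric in the $n$ coordinates. It vanishes when the first coordinate is negative, hence when any coordinate is negative. Write vectors as $(\delta,t)$ with $\delta\in\bq^{n-1}$. Then \eqref{jump} gives
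\begin{equation}\label{cube}
c_F(\delta,t)=u(\delta,t)-u(\delta,-t)\qquad(\delta\ne0,\ t>0).
\end{equation}

We first show that $a_{n-1}<l_n$. Write $X^{(\delta,t)}=Y^\delta z^t$, and write $\delta\succeq\delta'$ if all partial sums of $\delta-\delta'$ are non-negative. If $wv$ has last coordinate $\pm l_j$, then $w$ and $s_nw$ together contribute to $U_\lambda/(1-z^{2l_n})$ a term
\[
\pm Y^\delta q_j(z),\qquad q_j(z)=\frac{z^{l_n-l_j}-z^{l_n+l_j}}{1-z^{2l_n}},\qquad\delta\succeq0 .
\]
If $l_j/l_n\in\bz$, then $q_j$ is a Laurent polynomial invariant under $z\mapsto z^{-1}$. Since $n$ is active, there is a largest $k$ with $l_k/l_n\notin\bz$. For $j\le k$, the partial sums of the first $n-1$ coordinates of $wv$ are at most those of $(l_1,\dots,l_{k-1},l_{k+1},\dots,l_n)$. So every term with $j\le k$ has
\[
\delta\succeq\delta^*:=(0,\dots,0,a_k,\dots,a_{n-1}).
\]
Equality holds for exactly one term, and that term has $j=k$.

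It follows that for $\delta\neq0$ the coefficient of $Y^\delta$ in $\log U_\lambda$ is an invariant Laurent polynomial unless $\delta\succeq\delta^*$. For $\delta=\delta^*$ it differs from such a polynomial by $\pm q_k$. In the expansion of $q_k$ in increasing powers of $z$, the coefficient of $z^t$ minus that of $z^{-t}$ equals $\pm1$ whenever $t\equiv\pm(l_n-l_k)\pmod{2l_n}$. There is such a $t$ with $0<t<l_n$, and $c_F(\delta^*,t)\ne0$ by \eqref{cube}. Exchanging the last two coordinates gives $c_F(\delta',a_{n-1})\ne0$, where $\delta'$ is $\delta^*$ with its last entry replaced by $t$. By \eqref{cube} we must have $\delta'\succeq\delta^*$. Hence $a_{n-1}\le t<l_n$.

Put $b=a_{n-1}$. Consider vectors $(\delta,t)$ with $\delta\ne0$, $t>0$ and coordinate sum $2b$. The coefficients of $\al_n$ in $(\delta,t)$ and $(\delta,-t)$ are $2b/m$ and $(2b-2t)/m$, and both are less than $a_n$. By \eqref{cube} and Proposition \ref{values}(i), such vectors satisfy
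\begin{equation}\label{cube2}
c_F(\delta,t)=0\quad\text{if }t\ne b,\qquad c_F(\delta,b)=-u(\delta,-b).
\end{equation}
In particular $c_F(b\varepsilon_{n-1}+b\varepsilon_n)=-u(b\al_{n-1})=1$. By symmetry and \eqref{cube2}, we get $u(b\al_r+\dots+b\al_{n-1})=-1$ for every $r<n$. Thus $a_r\le b$.

Suppose that some $a_r<b$, and take $r<n$ maximal with this property. Proposition \ref{values}(ii) for $K=\{r,\dots,n-1\}$, together with \eqref{cube2}, gives
\[
c_F\big(a_r\varepsilon_r+(b-a_r)\varepsilon_{r+1}+b\varepsilon_n\big)=1.
\]
Exchanging the coordinates $r$ and $n$ contradicts \eqref{cube2}.

So $a_1=\dots=a_{n-1}=b$, and $b>1$ because $\Pi(G)\ne\emptyset$. By Lemma \ref{gcd} and primitivity,
\[
\gcd(b,\,m_{n-1,n}a_n)=\gcd(a_n,\,m_{n,n-1}b)=1.
\]
Hence $n-1$ and $n$ move each other and are linked. This contradicts Lemma \ref{components}.

\vskip 1.5mm\noindent
\emph{Case 2: type $F_4$.} Number the vertices along the diagram, with $\al_1,\al_2$ long, and assume that $\Pi(F)\subseteq\{1,2\}$. Primitivity means that
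\begin{equation}\label{F4prim}
\gcd(2a_1,2a_2,a_3,a_4)=1.
\end{equation}
By \eqref{IH}, neither $J=\{1,2,3\}$ nor $J=\{2,3,4\}$ has $J$--active vertices of both lengths. By Lemma \ref{gcd}, this means:
\begin{enumerate}
\item[(a)] either $a_1=a_2$ divides $a_3$, or $a_3$ divides $2a_1$ and $2a_2$;
\item[(b)] either $a_3=a_4$ divides $2a_2$, or $a_2$ divides $a_3$ and $a_4$.
\end{enumerate}
If $a_1=a_2$ divides $a_3$, then it divides $a_4$ by (b). Then $a_1=a_2=1$ and $\Pi(F)=\emptyset$. So the second alternative of (a) holds. In the same way, the first alternative of (b) would now give $a_3=a_4=1$ and $\Pi(G)=\emptyset$. So $a_2$ divides $a_3$, $a_4$ and $2a_1$. By \eqref{F4prim}, $a_2=1$. Hence $a_1>1$, and either $a_3=1<a_4$, or $a_3=2$ and $a_4$ is odd.

Denote $\sum b_i\al_i$ by the string $b_1b_2b_3b_4$. The function $c_F$ is invariant under $s_2,s_3,s_4$, so it vanishes when $b_1=0$. The function $c_G$ is invariant under $s_1$. Let $\gamma=11b_3b_4$ be a root. Then $s_1\gamma=01b_3b_4$, and $c(\gamma)=1$ because $a_1>1$. Therefore
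\[
c_F(\gamma)=1-c_G(s_1\gamma)=1-c(s_1\gamma)=-u(01b_3b_4).
\]
Proposition \ref{values}(ii) and (i) now give the following values.
\[
\begin{array}{c|c|c|c}
 & c_F=1\text{ at} & c_F=0\text{ at} & \text{exchanged by}\\ \hline
a_3=1,\ a_4>1 & 1110 & 1111 & s_4\\
a_3=2,\ a_4\ge3 & 1120 & 1122 & s_4\\
a_3=2,\ a_4=1 & 1121 & 1111 & s_3
\end{array}
\]
Each row contradicts the invariance of $c_F$.
\end{proof}

\subsection{Absolute irreducibility}
We normalize all divisors of $\chi$ in $\bc[P_\bq]$ as in Lemma \ref{normal}. The group $W$ acts on them, with $w*F$ the normalization of $wF$. For $w\in W_J$, the polynomial $(w*F)|_J$ is the normalization of $w(F|_J)$.

Say that $F$ \emph{owns} the pair $(w,i)$ if $i\in\Pi(w^{-1}*F)$. The Newton polytope of $F$ is a Minkowski summand of that of $\chi$, so the fan of Weyl chambers refines its normal fan. The face attached to the wall between the chambers $w$ and $ws_i$ is an edge parallel to $w\al_i$ if $F$ owns $(w,i)$, and is a point otherwise. Every edge arises in this way. In particular, every non-unit divisor owns a pair.

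By Proposition \ref{edge}, two factors in a factorization of $\chi$ never own the same pair. So $\chi$ is a finite product of irreducible elements of $\bc[P_\bq]$. These are prime, since $\bc[P_\bq]$ is a directed union of Laurent polynomial rings, and they are pairwise distinct. Their Newton polytopes have dimension at least two, because a non-unit supported on a line is reducible in $\bc[P_\bq]$.

For active $i$, let $F_i$ be the irreducible factor with $F_i|_i=[a_i](X_i)$, and let $H_i\subseteq W$ be its stabilizer. The irreducible factor that owns $(w,i)$ is $w*F_i$. The automorphisms of $\bc$, and the substitutions $X_k^{1/M}\mapsto\eta X_k^{1/M}$ with $\eta^M=1$, fix $\chi$ and $[a_i](X_i)$. So they fix $F_i$, and thus $F_i\in\bz[X_1,\dots,X_n]$.

\begin{lem}\label{stab}
Let $i$ be active and let $i\in J\subseteq I$.
\begin{enumerate}
\item[(i)] If $U_\lambda|_J$ is a product of binomials $1-X^{d\al}$ with $\al$ a positive root, then $[a_i](X_i)$ divides $F_i|_J$, and $H_i$ contains every $w\in W_J$ with $w\al_i=\pm\al_i$. In particular, $H_i$ contains $s_i$ and all $s_j$ with $j$ not adjacent to $i$.
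\item[(ii)] If $J\ne I$ is connected and $i$ is $J$--active, then $W_J\subseteq H_i$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), $F_i|_J$ is a product of polynomials in the single monomials $X^\al$, and the one for $\al=\al_i$ is $F_i|_i$. This polynomial also divides $(w*F_i)|_J$. In (ii), $C^J$ divides $F_i|_J$ by \eqref{IH}, so it divides $(w*F_i)|_J$ for every $w\in W_J$. In both cases $i\in\Pi(w*F_i)$, whence $w*F_i=F_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The product of a $W$--orbit of irreducible factors is stable. By Proposition \ref{stable}, there is only one orbit. It remains to show that $H_i=W$ for some active $i$.

\vskip 1.5mm\noindent
\emph{Case 1: $n\ge4$.} Choose a vertex $i$ that is moved by a neighbour $k$. For each neighbour $j$ of $i$, Lemma \ref{stab}(ii) with $J=\{i,j,k\}$ gives $s_j\in H_i$. Together with Lemma \ref{stab}(i), this shows that $H_i=W$.

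\vskip 1.5mm\noindent
\emph{Case 2: $n=3$.} Let $2$ be the middle vertex. Lemma \ref{stab} finishes the proof if $2$ moves an end vertex, or if both end vertices move $2$. Otherwise we can label the ends so that $3$ moves $2$ and no other vertex moves a neighbour. Then $a_3\mid m_{32}a_2\mid m_{32}m_{21}a_1$, so $a_3=d_3=1$. Moreover $s_2,s_3\in H_2$, and Lemma \ref{stab}(i) applies to $J=\{1,2\}$. Suppose that $s_1\notin H_2$. Put $F=F_2$ and $F'=s_1*F$, so that $FF'$ divides $\chi$.

Assume first that $m_{12}m_{21}=1$. Then $a_1=a_2=:a$. Let $\zeta$ be a primitive $a$-th root of unity. The polynomials $F|_{12}$ and $F'|_{12}$ are divisible by $[a](X_2)$ and $[a](X_1X_2)$ respectively. So $F$ and $F'$ both vanish at $(1,\zeta,0)$, and $X_3^2$ divides $\chi(1,\zeta,X_3)$. It then also divides the value of $U_\lambda/(1-X_1)$ at $(1,\zeta,X_3)$. On the other hand, put $b=a+m_{23}$. By Lemma \ref{weyl}, the coefficient of $X_3$ in $-U_\lambda$ is
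\[
(1-X_1^a)-X_2^b(1-X_1^{a+b})+X_1^aX_2^{a+b}(1-X_1^b).
\]
Dividing by $1-X_1$ and evaluating at $(1,\zeta)$ gives $a(1-\zeta^{m_{23}})$. This is non-zero because $3$ moves $2$, a contradiction.

Assume next that $m_{12}m_{21}=2$. Then $s_1s_2s_1$ fixes $\al_2$, so it lies in $H_2$. The subgroup $\langle s_2,s_3,s_1s_2s_1\rangle$ has type $D_3$ and index two. Hence $\chi=FF'$, and $s_1$ fixes neither factor. By Lemma \ref{stab}(i), the vertex $1$ is inactive, so $a_1=1$. Since $a_2>1$ divides $m_{21}a_1$, we get $a_2=m_{21}=2$. Thus $\lie g$ has type $C_3$ and $\lambda$ is the middle fundamental weight, so $\dim L(\lambda)=14$. Both $F$ and $F'$ have integer coefficients and constant term $1$, so $F'=\pm X^\eta s_1F$ for some $\eta$. Evaluating at $(1,1,1)$ gives $14=\pm F(1,1,1)^2$, which is impossible.

\vskip 1.5mm\noindent
\emph{Case 3: $n=2$.} Let $I=\{i,j\}$ with $i$ active. Put $F=F_i$ and $H=H_i$, and suppose that $H\ne W$. By Lemma \ref{stab}(i), $H$ contains the reflection in every root parallel to an edge of the Newton polygon of $F$. There are at least two such reflections. So either $H$ has order $4$ and the type is $B_2$ or $G_2$, or $H$ has order $6$ and the type is $G_2$. If $H$ has order $4$, then it preserves the line $\bq\al_i$ and the polygon is a rectangle.

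In type $B_2$, an edge orthogonal to $\al_i$ comes from a pair $(w,i)$. As $F$ owns this pair, $w\in H$. But $w$ does not preserve $\bq\al_i$, a contradiction.

In type $G_2$, put $\gamma_i=2\al_i+m_{ji}\al_j$ and $\gamma_j=2\al_j+m_{ij}\al_i$. The root $\gamma_i$ is conjugate to $\al_i$ and orthogonal to $\al_j$, and symmetrically for $\gamma_j$.

Suppose that $|H|=6$. Then $\chi=F\cdot(s_j*F)$ and $s_j$ fixes neither factor. So $j$ is inactive, and $s_j*F=s_jF$. The pairs owned by $F$ are the $(w,i)$ with $w\in H$. Its polygon is therefore the equilateral triangle with vertices $0$, $(a_i-1)\al_i$ and $(a_i-1)\gamma_i$. As $H$ permutes the sides transitively, the terms of $F$ on the side along $\gamma_i$ add up to $[a_i](X^{\gamma_i})$. Hence $c_F(\gamma_i)=1$. Since $s_j\gamma_i=\gamma_i$, we obtain $c(\gamma_i)=2$, that is, $u(\gamma_i)=1$. But the coefficient of $\al_i$ in $\gamma_i$ is $2\le a_i$. So $u(\gamma_i)\le0$ by Proposition \ref{values}(i) and (iii), a contradiction.

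Finally, suppose that $|H|=4$. The rectangle has a corner at $0$, with sides along $\al_i$ and $\gamma_j$. In particular $j$ is active too. Let $\Lambda$ be the open cone spanned by $\al_i$ and $\gamma_j$. The function $c_F$ is supported in the closure of $\Lambda$, so \eqref{jump} gives
\begin{equation}\label{rect}
c_F(\beta)=u(\beta)-u(s_i\beta)\qquad(\beta\in\Lambda).
\end{equation}
Choose $w\in W$ with $w\gamma_j=\al_j$ and $w\al_i=\gamma_i$. Then $wF$ is normalized and $(wF)|_j\ne1$, so $wF=F_j$. The analogue of \eqref{rect} for $F_j$ gives
\[
c_F(\beta)=c_{F_j}(w\beta)=u(w\beta)-u(s_jw\beta)\qquad(\beta\in\Lambda).
\]
The coefficient of $\al_i$ in $w\beta$, and in $s_jw\beta$, is $\beta(h_i)$. By Proposition \ref{values}(i), $c_F(\beta)=0$ for all $\beta\in\Lambda$ with $\beta(h_i)<a_i$.

Now let $T=m_{ij}a_j$, and let $t$ be the multiple of $a_i$ nearest to $T/2$. Since $a_i\nmid T$, we have $0\le t\le T$ and $0<|2t-T|<a_i$. The vectors $t\al_i+a_j\al_j$ and $(T-t)\al_i+a_j\al_j$ are exchanged by $s_i$. One of them, say $\beta$, lies in $\Lambda$ and has $\beta(h_i)=|2t-T|<a_i$. By \eqref{rect} and Proposition \ref{values}(iii), $c_F(\beta)=\pm1$. This contradiction completes the proof.
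\end{proof}

\begin{cor}
Let $\mathbf G$ be a simply connected simple complex algebraic group of rank at least two, let $\lambda\neq0$ be primitive and let $k\ge1$. Then $g\mapsto\operatorname{tr}(g^k,L(\lambda))$ is irreducible in the ring of regular functions on a maximal torus, and in the ring of regular functions on $\mathbf G$.
\end{cor}
\begin{proof}
The map $e^\mu\mapsto e^{k\mu}$ is an automorphism of $\bc[P_\bq]$, which gives the first claim. The function is then irreducible in $\bc[P]^W$, the ring of regular class functions. By \cite[Section 3]{R14}, an irreducible element of that ring remains irreducible among all regular functions on $\mathbf G$.
\end{proof}

\subsection{Factorization in the Grothendieck ring}
We return to an arbitrary indecomposable symmetrizable Kac--Moody algebra. By Lemma \ref{normal}, a divisor of $\ch L(\lambda)$ in $\mathcal K$ has the form $\pm e^\mu F$, with $F$ stable and admissible. Invariance under $s_i$ shows that $\mu(h_i)=\deg F|_i$.

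\begin{thm}\label{KMthm}
Let $\lambda$ be primitive. The map $\pm e^\mu F\mapsto\Pi(F)$ is a bijection from the divisors of $\ch L(\lambda)$ in $\mathcal K$, taken up to units, to the unions of connected components of $\Gamma(\lambda)$. Disjoint unions correspond to products.
\end{thm}
\begin{proof}
By Lemma \ref{components}, $\Pi(F)$ is a union of components. By Proposition \ref{edge} and Lemma \ref{inv}, the function $c_F\circ s_i-c_F$ equals $c\circ s_i-c$ for $i\in\Pi(F)$, and is zero otherwise. Suppose that $F,F^{(1)},\dots,F^{(k)}$, $k\ge0$, come from divisors and that $\Pi(F)=\bigsqcup_r\Pi(F^{(r)})$. Then $F/\prod_rF^{(r)}$ has a $W$--invariant logarithm. So it is a $W$--invariant series with integer coefficients and constant term $1$. The corresponding highest weights differ by a $W$--invariant weight. Hence the first divisor is a unit times the product of the others. Conversely, for a unit $\pm e^\mu F$ both $\mu$ and $-\mu$ are dominant, so $\Pi(F)=\emptyset$. Only surjectivity remains to be proved.

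Let $\Pi_1$ be a union of components. Write
\[
\chi=\prod_{\beta\in Q_+\setminus\{0\}}(1-X^\beta)^{-\nu(\beta)},\qquad\nu(\beta)\in\bz,
\]
and extend $\nu$ by zero. Then $c(\beta)=\sum_{k\ge1}\nu(\beta/k)/k$. If $i\in\Pi_1$, $j\notin\Pi_1$ and $W_{ij}$ is finite, then
\begin{equation}\label{closed}
\sum_{w\in W_{ij}}(-1)^{\ell(w)}\nu(w\beta)=0\quad\text{for all }\beta.
\end{equation}
Indeed, this holds for $c$: either $j$ is active and not linked to $i$, or $j$ is inactive and $c$ is $s_j$--invariant. It passes to $\nu$ by M\"obius inversion.

We construct a function $f:Q\setminus\{0\}\to\bz$, supported in $Q_+$, such that
\begin{equation}\label{cocycle}
f(s_i\beta)-f(\beta)=
\begin{cases}\nu(s_i\beta)-\nu(\beta)&\text{if }i\in\Pi_1,\\ 0&\text{if }i\notin\Pi_1.\end{cases}
\end{equation}
We do so on one orbit $W\beta$ at a time. Label the edge from $w$ to $s_iw$ in the Cayley graph of $W$ by the right side of \eqref{cocycle}, evaluated at $w\beta$. Reversing an edge changes the sign of its label. The labels also sum to zero around each cycle $W_{ij}w$ with $W_{ij}$ finite. This is clear if both or neither of $i,j$ lie in $\Pi_1$, and it is \eqref{closed} otherwise. By the Coxeter presentation of $W$, the labels are the increments of a function $\tilde f:W\to\bz$, unique up to an additive constant. If $\sigma\beta=\beta$, then right multiplication by $\sigma$ preserves the labels, so $\tilde f(w\sigma)-\tilde f(w)$ does not depend on $w$.

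Suppose that $W\beta\subseteq Q_+$, and choose $\beta$ of least height in its orbit. Then $\beta$ is antidominant, so its stabilizer is generated by simple reflections \cite[Proposition 3.12]{K}. The edges inside the stabilizer have label zero. Hence $\tilde f(w\sigma)=\tilde f(w)$ whenever $\sigma\beta=\beta$, and $\tilde f$ descends to the orbit.

Otherwise, the set $N=\{w:w\beta\notin Q_+\}$ is non-empty. Let $\mathcal C$ be the open fundamental chamber. Then $w\in N$ exactly when $w^{-1}\mathcal C$ meets the half-space $\beta<0$. The Tits cone is convex \cite[Proposition 3.12]{K}, and any two chambers are separated by finitely many walls. So a generic segment in this half-space joining two such chambers passes through a gallery of such chambers. Thus $N$ is connected in the Cayley graph. All edges inside $N$ have label zero, so we can normalize $\tilde f$ to vanish on $N$. As $N\sigma=N$ whenever $\sigma\beta=\beta$, the function $\tilde f$ again descends to the orbit, and it vanishes outside $Q_+$. This constructs $f$.

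Put $F=\prod_\beta(1-X^\beta)^{-f(\beta)}$ and $G=\chi/F$. For $j\notin\Pi_1$, the function $f$ is $s_j$--invariant and supported in $Q_+$, so $F|_j=1$ and $s_jF=F$. For $i\in\Pi_1$, the same argument applied to $\nu-f$ gives $G|_i=1$ and $s_iG=G$. Choose $\mu\in P$ with $\mu(h_i)=\lambda(h_i)$ for $i\in\Pi_1$ and $\mu(h_j)=0$ for $j\notin\Pi_1$. Then
\[
\ch L(\lambda)=(e^\mu F)(e^{\lambda-\mu}G).
\]
Each simple reflection fixes the product and one of the factors, hence both factors. So both lie in $\mathcal K$, and $\Pi(F)=\Pi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introKM}]
By Theorem \ref{KMthm}, the factorization exists and is unique, with one irreducible factor for each component of $\Gamma(\lambda)$. In (i) this graph is connected, by Corollary \ref{simplylaced}. In (ii) every active vertex is moved by all its neighbours. By Proposition \ref{link}, two active vertices $i,j$ are then linked exactly when $W_{ij}$ is finite.
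\end{proof}

\begin{rem}
In infinite type we have treated only primitive weights. We do not know whether the conclusion of Theorem \ref{introKM}(ii) holds for all of them without the divisibility hypothesis.
\end{rem}

\subsection{Examples}
Let $\omega_i$ denote the fundamental weights.

\begin{example}
Take $\lambda=3\omega_1+2\omega_2$ in type $G_2$, with $\al_1$ short, or $\lambda=2\omega_1+3\omega_4$ in type $F_4$, with $\al_1$ long. In both cases $\lambda+\rho$ belongs to the family for which \cite{R14} needs Assumption NMFG. Both weights are primitive, so their characters are irreducible in $\bc[P_\bq]$.
\end{example}

\begin{example}
In type $B_n$, the weight $\lambda=\omega_1+\omega_n$ has $d_\al=2$ for short roots and $d_\al=1$ for long roots. Here
\[
\ch L(\omega_1+\omega_n)=\big(\ch L(\omega_1)-1\big)\ch L(\omega_n).
\]
The spin character $\ch L(\omega_n)$ is a product of binomials, and the other factor is $e^{\omega_1}C_\lambda$. This description holds for $n\ge3$. For $n=2$ we have instead $\lambda=\rho$, all $d_\al$ equal $2$, and $C_\lambda=1$.
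\end{example}

\begin{example}
For $A_1^{(1)}$, the weight with $(a_1,a_2)=(3,5)$ is primitive, and $s_1s_2$ has infinite order. Its character is therefore a product of exactly two irreducible elements of $\mathcal K$. By contrast, for $A_r^{(1)}$ with $r\ge2$, or for $E_8^{(1)}$ or $E_{10}$, the character of an infinite dimensional $L(\lambda)$ is irreducible in $\mathcal K$ whenever $\gcd(a_1,\dots,a_n)=1$.
\end{example}

\end{document}
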